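# Zariski openness of uniform K-stability and quasi-projectivity of the moduli of cscK manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that uniform K-stability is Zariski open in families of klt pairs, in every dimension and for every polarization. It follows that cscK manifolds with finite automorphism group form a Zariski open set in any smooth polarized family. We prove the analogous statement for weighted extremal metrics, and show that the cscK and extremal loci are always constructible. Finally, we prove that polarized cscK manifolds with finite automorphism group and fixed Hilbert polynomial have a quasi-projective coarse moduli space.

## 1. Introduction

Apostolov, Jubert and Lahdili [AJL] proved that a weighted extremal Kähler metric forces coercivity of the weighted Mabuchi energy, and hence uniform weighted K-stability. For polarized manifolds the converse is now known. It builds on work of Chen–Cheng, C. Li, Di Nezza–Jubert–Lahdili and Han–Liu, and was completed in [BJ3, DZ, Tr, JP].

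Uniform K-stability is, however, an infinite system of inequalities, involving test configurations of unbounded degree. So this Yau–Tian–Donaldson (YTD) correspondence does not say that the existence of a canonical metric is an algebraic condition in families. Nor does it produce an algebraic moduli space. These are the two questions we address.

We work over $\mathbb C$. Points are closed points, varieties are irreducible, and $\operatorname{Aut}(X,L)$ is taken modulo scalars. A *klt family* $(\mathcal X,\Delta,L)\to B$ consists of:

- a flat projective morphism to a normal variety $B$, with normal connected fibres of dimension $n\ge1$;
- a relatively ample line bundle $L$;
- an effective $\mathbb Q$-divisor $\Delta$ containing no fibre, such that $K:=K_{\mathcal X/B}+\Delta$ is $\mathbb Q$-Cartier and every $(X_b,\Delta_b)$ is klt.

Let $\sigma(b)$ be the infimum of $M^{\rm NA}/J^{\rm NA}$ over the nontrivial normal ample test configurations of $(X_b,\Delta_b,L_b)$. The fibre is uniformly K-stable when $\sigma(b)>0$ [BHJ].

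**Theorem A.** *In any klt family, $\sigma$ is lower semicontinuous for the Zariski topology. In particular, uniform K-stability is Zariski open.*

**Theorem B.** *Let $(\mathcal X,L)\to B$ be a smooth family of connected polarized manifolds over a variety.*

1. *The set of $b$ such that $\operatorname{Aut}(X_b,L_b)$ is finite and $c_1(L_b)$ contains a cscK metric is Zariski open.*
2. *Let a torus $T$ act on $(\mathcal X,L)$ over $B$, faithfully on the fibres. Let $v,w_0$ be smooth positive functions on the moment polytope. The set of $b$ such that $T$ is a maximal torus of $\operatorname{Aut}(X_b,L_b)$ and $c_1(L_b)$ contains a $(v,w_0)$-extremal metric is Zariski open.*
3. *With no assumption on automorphisms, the set of $b$ such that $c_1(L_b)$ contains a cscK metric is constructible. The same holds for extremal metrics.*

Openness fails for the cscK locus in (3), as Tian's deformations of the Mukai–Umemura threefold show.

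**Theorem C.** *Polarized cscK manifolds $(X,L)$ with finite $\operatorname{Aut}(X,L)$ and fixed Hilbert polynomial form a separated Deligne–Mumford stack of finite type. Its coarse moduli space is a quasi-projective scheme.*

### Previous results

Openness in the Euclidean topology is classical [FS]. The moduli space was constructed as a complex space by Fujiki–Schumacher [FS] and Dervan–Naumann [DN].

For anticanonically polarized Fano varieties, Theorem B(1) is due to Donaldson [D2] and Odaka [O], and openness of uniform K-stability to Blum–Liu [BL]. Zhang–Zhou [ZZ] proved B(1) for surfaces under a uniform Sobolev bound. Quasi-projectivity was known for special classes, notably manifolds with semiample canonical bundle [Vi] and Fano varieties (see [Xu]).

For general polarizations, the best previous result I know is Dervan's [De]: when the automorphism groups are finite, the cscK locus is a *countable intersection* of Zariski open sets. That paper records Zariski openness, and the algebraicity and quasi-projectivity of the moduli space, as conjectural.

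Theorem A is independent of the YTD correspondence. Theorems B and C use it, in the form stated in §6. We do not prove openness of K-semistability, ampleness of the CM line bundle, or a version of Theorem C with infinite automorphism groups.

### Method

We show that a test configuration of a fibre Zariski-near $b_0$ can be transferred to $X_{b_0}$, with almost the same energies and almost no increase of the Mabuchi functional (Theorem 3.1). To do so, we replace the Mabuchi functional by a difference quotient $\mathcal D$ built from a log canonical ring. This quotient can be tested on a bounded family (§4). It does not increase under specialization, by an extension theorem for log pluricanonical forms (§5).

The functional $\mathcal D$ is close in spirit to the $K^\beta$-functionals and log discrepancy models of Darvas–Zhang [DZ], and to Boucksom–Jonsson's differentiation of the energy with respect to the polarization. Uniform approximation by multiplier ideals and specialization of filtrations are adapted from Blum–Jonsson and Blum–Liu [BL]. The extension argument is an algebraic form of the Berndtsson–Păun $L^{2/m}$ iteration.

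## 2. Preliminaries

Fix a klt family. Fix also an algebraic torus $T$ acting on $(\mathcal X,\Delta,L)$ over $B$, faithfully on the fibres. For Theorems A, B(1) and C, the reader may take $T$ trivial and all weights constant. We write $(X,\Delta,L)$ for a fibre and put $V=L^n$.

### 2.1. Potentials

We use the language of [BHJ, BJ1]. Let $X^{\rm div}$ be the set of valuations $c\operatorname{ord}_F$, with $F$ a prime divisor over $X$ and $c\in\mathbb Q_{\ge0}$. The log discrepancy $A=A_{X,\Delta}$ vanishes at the trivial valuation $\nu_{\rm triv}$ and is positive elsewhere.

For an ample linearized $\mathbb Q$-line bundle $L$, let $\mathcal H(L)$ be the set of functions on $X^{\rm div}$ of the form
$$\varphi(\nu)=\max_i\big(\lambda_i-\nu(s_i)/m\big).\tag{2.1}$$
Here $\lambda_i\in\mathbb Q$, and the $s_i\in H^0(mL)$ are nonzero $T$-eigensections without common zeros. These functions correspond to the normal ample $T$-equivariant test configurations. We have $\min\lambda_i\le\varphi\le\max\lambda_i=\varphi(\nu_{\rm triv})$.

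The set $\mathcal H(L)$ is stable under maxima, rational convex combinations, and the scalings $\varphi\mapsto t\varphi(\cdot/t)$ for $t\in\mathbb Q_{>0}$. If $\Theta$ is ample, then $\mathcal H(L)\subset\mathcal H(L+\Theta)$.

Replacing the $s_i$ by powers, assume $m\lambda_i\in\mathbb Z$. A *model* for $\varphi$ is a $T\times\mathbb G_m$-equivariant projective log resolution $\rho:\mathcal Y\to X\times\mathbb A^1_\tau$ of $\Delta\times\mathbb A^1+X\times\{0\}$ and of the fractional ideal generated by the $\tau^{-m\lambda_i}s_i$. Write $\operatorname{div}\tau=\sum e_jZ_j$ on $\mathcal Y$.

Each $\nu$ extends to $X\times\mathbb A^1$ by $\tilde\nu(\sum f_k\tau^k)=\min(\nu(f_k)+k)$. We have $e_j^{-1}\operatorname{ord}_{Z_j}=\tilde\nu_j$ for some $T$-invariant $\nu_j\in X^{\rm div}$. For any function $f$ put $D_f=\sum e_jf(\nu_j)Z_j$. Then $\varphi(\nu)=\tilde\nu(D_\varphi)$, and $\rho^*L+D_\varphi$ is semiample.

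### 2.2. Energies

A *weight* is a smooth function $g$ on the real character space of $T$. Set
$$\mathrm{MA}_{g,L}(\varphi)=\sum_je_j\Big(\int_{Z_j}g(m_\Omega)\,\Omega^n\Big)\delta_{\nu_j},\qquad E_{g,L}(\varphi)=\int_0^1\!\!\int\varphi\,\mathrm{MA}_{g,L}(s\varphi)\,ds.$$
Here $\Omega$ is an invariant curvature form of $\rho^*L+D_\varphi$, and $m_\Omega$ is its moment map. These expressions are independent of the choices, and they make sense without positivity. We omit $L$ when it is clear, and we omit $g$ when $g=1$.

For $\varphi\in\mathcal H(L)$ we may take $\Omega\ge0$, with $m_\Omega$ valued in the moment polytope $\Pi(L)$. So $\mathrm{MA}_g$ lies between $(\min_{\Pi(L)} g)\,\mathrm{MA}$ and $(\max_{\Pi(L)} g)\,\mathrm{MA}$. Put
$$J(\varphi)=V\sup\varphi-E(\varphi),\qquad I(\varphi,\psi)=\int(\varphi-\psi)\big(\mathrm{MA}(\psi)-\mathrm{MA}(\varphi)\big).$$

We use three groups of standard facts. See [BHJ], [BJ1, §§3, 7] and [BJ2, §3], and see [HL, BJ3] for weights.

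**(E1)** The derivative of $E_g$ along segments is $\mathrm{MA}_g$. If $g\ge c\ge0$ on $\Pi(L)$, then on $\mathcal H(L)$
$$E_g(\psi)-E_g(\varphi)\le\int(\psi-\varphi)\,\mathrm{MA}_g(\varphi)-\frac{c}{n+1}I(\varphi,\psi).\tag{2.2}$$
This is the unweighted inequality combined with the concavity of $E_{g-c}$. The concavity comes from the equivariant Poincaré–Lelong formula, by which the Hessian of $E_g$ in a direction $f$ is
$$-n\sum_{j<k}e_je_k\big(f(\nu_j)-f(\nu_k)\big)^2\int_{Z_j\cap Z_k}g(m_\Omega)\,\Omega^{n-1}.$$

**(E2)** The functional $J$ is convex, and $I(\varphi,0)/(n+1)\le J(\varphi)\le I(\varphi,0)$. The functional $I$ satisfies the triangle inequality up to a dimensional factor, and $I(\max(\varphi,\psi),\psi)\le I(\varphi,\psi)$. There is $\gamma=\gamma(n)\in(0,1)$ such that, if $J(\varphi),J(\psi),J(\chi)\le S$, then
$$\Big|\int(\varphi-\psi)\big(\mathrm{MA}(\chi)-\mathrm{MA}(0)\big)\Big|\le C_nI(\varphi,\psi)^\gamma S^{1-\gamma}.$$
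Since $\mathrm{MA}(0)=V\delta_{\nu_{\rm triv}}$, normalizing $\varphi,\psi$ and comparing both with their maximum gives
$$\int\big|\varphi-\psi-\sup\varphi+\sup\psi\big|\,\mathrm{MA}(\chi)\le C_nI(\varphi,\psi)^\gamma S^{1-\gamma}.\tag{2.3}$$

**(E3)** Let $\mathcal F$ be a $T$-invariant, multiplicative, linearly bounded filtration of a Veronese subring of the section ring of $L$. We divide the filtration index by the degree $k$, which is always taken sufficiently divisible. Choose an adapted eigenbasis $(s_i)$ of $H^0(kL)$, with characters $\alpha_i$ and jumps $\lambda_i$. The limit
$$E_g(\mathcal F)=\lim_k\frac{n!}{k^n}\sum_ig(\alpha_i/k)\lambda_i$$
exists. For a function $f$ bounded below, define
$$\mathcal F_f^\lambda H^0(kL)=\{s:\ \nu(s)/k+f(\nu)\ge\lambda\ \text{ for all }\nu\in X^{\rm div}\}.$$
Then:

- (a) $E_g(\mathcal F_\varphi)=E_g(\varphi)$ for $\varphi\in\mathcal H(L)$.
- (b) Suppose $\mathcal F$ has rational jumps, and put $\varphi_k=\max_i(\lambda_i-\nu(s_i)/k)$. Then $E_g(\varphi_k)\to E_g(\mathcal F)$ as $k$ becomes more divisible, uniformly for $|g|\le1$.

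The uniformity in (b) follows from the case $g=1$. Indeed, the filtration generated in degree $k$ lies in both $\mathcal F$ and $\mathcal F_{\varphi_k}$ and has energy $E(\varphi_k)$. Moreover $\mathcal F'\subset\mathcal F$ implies $|E_g(\mathcal F)-E_g(\mathcal F')|\le\sup|g|\,(E(\mathcal F)-E(\mathcal F'))$.

### 2.3. The Mabuchi functional

Fix weights $v,w$ with $v>0$ on $\Pi(L)$. Give $K$ its canonical linearization, and put
$$M(u)=\int A\,\mathrm{MA}_v(u)+\frac d{dt}\Big|_{t=0}E_{v,L+tK}(u)+E_w(u).$$
Up to the normalization of $w$, this is the weighted non-Archimedean Mabuchi functional of [BJ3]. For $v=1$ and $w=-nK\cdot L^{n-1}/V$ we have $M=V M^{\rm NA}$. We always have $J=VJ^{\rm NA}$. The functionals $M$, $J$ and $E_g$ are homogeneous under scaling.

Fix an integer $a\ge1$ such that $aL\pm K$ are relatively ample, and put $\Theta=aL-K$. The polytopes $\Pi(L+t\Theta)$, $0\le t\le1$, do not depend on the fibre. Norms of weights are taken on a fixed ball containing them.

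*The constants $C,c>0$ below do not depend on the fibre, on the potentials, on $g$, or on the small parameters $\varepsilon,\delta$.* For $u\le0$ write $\|u\|=-E(u)$.

**Lemma 2.1.** *Let $u\in\mathcal H(L)$ with $u\le0$. For $t\in[0,1]$ and $i=0,1,2$,*
$$|\partial_t^i\mathrm{MA}_{g,L+t\Theta}(u)|\le C\|g\|_{C^i}\,\mathrm{MA}(u/2),\qquad|\partial_t^iE_{g,L+t\Theta}(u)|\le C\|g\|_{C^i}\|u\|.$$

*Proof.* Take semipositive invariant forms $\Omega,\omega,\theta$ for $\rho^*L+D_u$, $\rho^*L$ and $\rho^*\Theta$. For $s\in[0,1]$, the mass of $\mathrm{MA}_{g,L+t\Theta}(su)$ at $\nu_j$ is
$$e_j\int_{Z_j}g\big(sm_\Omega+(1-s)m_\omega+tm_\theta\big)\big(s\Omega+(1-s)\omega+t\theta\big)^n.$$
Its $i$-th derivative in $t$ is bounded by $C\|g\|_{C^i}e_j\int_{Z_j}(\Omega+\omega+\theta)^n$. Since $2aL-\Theta$ is nef, this is at most $C\|g\|_{C^i}$ times the mass of $\mathrm{MA}(u/2)$ at $\nu_j$. This gives the first bound. The second follows by integrating in $s$, because $\int|u|\,\mathrm{MA}(u/2)\le2(n+1)\|u\|$. ∎

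Define
$$N(u)=\int(A-au)\,\mathrm{MA}_v(u)+aE_v(u)-\frac d{dt}\Big|_{t=0}E_{v,L+t\Theta}(u).$$
Differentiating the identity $E_{v,tL}(tu)=t^{n+1}E_{v(t\,\cdot),L}(u)$ at $t=1$ gives
$$M=N+E_{w'},\qquad w'(\alpha)=w+a\big(nv+\langle dv,\alpha\rangle\big).\tag{2.4}$$
By Lemma 2.1, for $u\le0$,
$$\min\{M(u),N(u)\}\ge c\int A\,\mathrm{MA}(u)-C\|u\|.\tag{2.5}$$

### 2.4. Level ideals

For $\varphi$ as in (2.1) and rational $\lambda\le\max\lambda_i$, put
$$h_\lambda(\nu)=\min\Big\{\sum c_i\nu(s_i)/m:\ c_i\ge0,\ \sum c_i=1,\ \sum c_i\lambda_i\ge\lambda\Big\}.$$
This function is convex in $\lambda$, and it vanishes for $\lambda\le\min\lambda_i$.

The minimum is attained at a vertex of a rational polytope. So $h_\lambda(\nu)=\nu(\mathfrak a)/d$ for some $d$, where $\mathfrak a$ is the base ideal of finitely many monomials in the $s_i$ lying in $H^0(dL)$.

Linear programming duality gives $h_\lambda(\nu)=\sup_{t>0}(\lambda-\varphi(t\nu))/t$. Hence, for any function $\ell$ on $X^{\rm div}$ that is homogeneous of degree one,
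$$\ell+\varphi\ge\lambda\ \text{ everywhere}\iff\ell\ge h_\lambda\ \text{ everywhere}.\tag{2.6}$$

## 3. The transfer theorem and the adjoint envelope

The following result is proved in §§3–5.

**Theorem 3.1.** *Fix $b_0\in B$ and $\eta,C_0>0$. There is a Zariski open neighbourhood $U$ of $b_0$ with the following property. Let $b\in U$, and let $u\in\mathcal H(L_b)$ satisfy*
$$\sup u=0,\qquad J(u)=1,\qquad M(u)\le C_0.\tag{3.1}$$
*Then there is $u_0\in\mathcal H(L_{b_0})$ with $\sup u_0=0$ such that*
$$M(u_0)\le M(u)+\eta,\qquad|E_g(u_0)-E_g(u)|\le\eta\|g\|_{C^1}\quad\text{for every weight }g.$$

Let $\varepsilon>0$ be small and rational, and put $L'=L+\varepsilon\Theta$. Then
$$L'+\varepsilon K=(1+a\varepsilon)L,$$
and $v\ge c>0$ on $\Pi(L')$. We write $E'_g,\mathrm{MA}'_g,I',J'$ for the objects attached to $L'$. On $\mathcal H(L)$ we have $\mathrm{MA}\le\mathrm{MA}'$. For $\varphi\in\mathcal H(L')$ set
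$$f_\varphi=\frac{\varphi+\varepsilon A}{1+a\varepsilon}.$$

**Lemma 3.2.** *Let $\varphi\in\mathcal H(L')$ and $f=f_\varphi$.*

1. *In the definition of $\mathcal F_f$, it suffices to use the finitely many valuations $\nu_j$ of any model for $\varphi$.*
2. *There is a largest $P\varphi\in\mathcal H(L)$ with $P\varphi\le f$. On the section ring of $L$ we have $\mathcal F_{P\varphi}=\mathcal F_f$.*
3. *$P\varphi=f$ on the support of $\mathrm{MA}(P\varphi)$.*

*Proof.* The log discrepancy of $\tilde\nu$ for the pair $(X\times\mathbb A^1,\Delta\times\mathbb A^1+X\times\{0\})$ is $A(\nu)$ [BHJ, §4]. So the crepant pullback of this boundary to a model $\mathcal Y$ is
$$\Delta'+\sum Z_j-G-D_A.$$
Here $\Delta'$ and $G$ are effective and horizontal, $\lfloor\Delta'\rfloor=0$, and $G$ is $\rho$-exceptional.

(1) The pair $(\mathcal Y,\Delta'+\sum Z_j)$ is log canonical. So $A(\nu)\ge\tilde\nu(D_A)$, and hence $f(\nu)\ge\tilde\nu(D_f)$, for all $\nu$. Suppose $\nu_j(s)/k+f(\nu_j)\ge\lambda$ for all $j$. Then the divisor $k^{-1}\rho^*\operatorname{div}s+D_f-\lambda\operatorname{div}\tau$ is effective. Applying $\tilde\nu$ gives the inequality for $\nu$.

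(2) Choose a general effective $H\sim_{\mathbb Q}\varepsilon^{-1}(\rho^*L'+D_\varphi)$ with small coefficients. For small rational $\kappa>0$, the boundary $\Gamma=\Delta'+\sum Z_j-\kappa\operatorname{div}\tau+H$ is klt, and
$$K_{\mathcal Y}+\Gamma\sim_{\mathbb Q}\frac{1+a\varepsilon}{\varepsilon}(\rho^*L+D_f)+G.$$
This divisor is big over $\mathbb A^1$. By [BCHM, Theorem 1.2], its section ring is finitely generated over $\mathbb C[\tau]$. Since $G$ is horizontal and exceptional, (1) identifies a Veronese subring with the Rees algebra
$$\bigoplus_k\bigoplus_{l\in\mathbb Z}\tau^{-l}\mathcal F_f^{l/k}H^0(kL).$$

Choose $k$ so that the $k$-th Veronese is generated in its first degree, by eigenvectors $\tau^{-l_i}s_i$. Put $\psi=\max_i(l_i-\nu(s_i))/k$. Then $\psi\le f$, so $\mathcal F_\psi\subset\mathcal F_f$. Generation gives the reverse inclusion at the indices occurring in this Veronese. Taking powers of sections then gives it at all indices.

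If $u\in\mathcal H(L)$ and $u\le f$, then the sections defining $u$ lie in the corresponding steps of $\mathcal F_f=\mathcal F_\psi$. So $u\le\psi$, and we may set $P\varphi=\psi$.

(3) Let $(\mathcal Z,\mathcal L)$ be the normal ample test configuration of $\psi$. A point $\nu$ of the support corresponds to a component $Z$ of $\mathcal Z_0$. For $\nu_j\ne\nu$, the centre of $\tilde\nu_j$ on $\mathcal Z$ does not contain $Z$. By ampleness, some $\mathbb G_m$-eigensection $\tau^{-l}s$ of some $k\mathcal L$ vanishes on all these centres but not on $Z$.

Thus the function $\nu'\mapsto\nu'(s)/k+\psi(\nu')$ attains its minimum $l/k$ at $\nu$, and it exceeds $l/k$ at every $\nu_j\ne\nu$. By (1) and (2), $\min_j(\nu_j(s)/k+f(\nu_j))=l/k$. Since $f\ge\psi$, this forces $\nu$ to be one of the $\nu_j$, with $f(\nu)=\psi(\nu)$. ∎

We can now define, for $\varphi\in\mathcal H(L')$,
$$\mathcal D(\varphi)=\frac{(1+a\varepsilon)E_v(P\varphi)-E'_v(\varphi)}{\varepsilon}.$$

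**Proposition 3.3.** *Fix $C_1>0$, on which the constants may depend, and let $\varepsilon$ be sufficiently small. Suppose $\varphi\in\mathcal H(L')$ satisfies $\sup\varphi=0$, $J'(\varphi)\le2$ and $\mathcal D(\varphi)\le C_1$. Then there is $u_0\in\mathcal H(L)$ with $\sup u_0=0$ and*
$$N(u_0)\le\mathcal D(\varphi)+C\varepsilon^\gamma,\qquad|E_g(u_0)-E'_g(\varphi)|\le C\varepsilon^\gamma\|g\|_{C^1}.$$

*Proof.* Put $\psi=P\varphi$, $p=-\sup\psi$ and $\iota=I'(\varphi,\psi)$. Evaluating $\psi\le f_\varphi$ at $\nu_{\rm triv}$ gives $p\ge0$. By (E2), both $J'(\varphi)$ and $J'(\psi)$ are at most $S:=C(1+\iota)$. By Lemma 3.2(3),
$$\varphi-\psi=-\varepsilon(A-a\psi)\le0\quad\text{on }\operatorname{supp}\mathrm{MA}(\psi).\tag{3.2}$$
So $|\varphi-\psi-p|\ge p$ on this support. Since $\mathrm{MA}(\psi)\le\mathrm{MA}'(\psi)$, estimate (2.3) for $L'$ gives $Vp\le C\iota^\gamma S^{1-\gamma}$. Applying (2.3) again, we obtain
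$$p+\int|\varphi-\psi|\,\mathrm{MA}'(\chi)\le C\iota^\gamma(1+\iota)^{1-\gamma}\quad\text{whenever }J'(\chi)\le S.\tag{3.3}$$
This applies to $\chi=\psi/2$ and to convex combinations of $\varphi$ and $\psi$. It also gives $\|\psi\|\le-E'(\psi)\le C(1+\iota)$.

By (2.2) for $L'$,
$$\varepsilon\mathcal D(\varphi)\ge(1+a\varepsilon)E_v(\psi)-E'_v(\psi)-\int(\varphi-\psi)\,\mathrm{MA}'_v(\psi)+c\iota.$$
Use Lemma 2.1 to expand $E'_v(\psi)$ to first order in $\varepsilon$ and to replace $\mathrm{MA}'_v(\psi)$ by $\mathrm{MA}_v(\psi)$. With (3.2) and (3.3), this gives
$$\varepsilon\mathcal D(\varphi)\ge\varepsilon N(\psi)+c\iota-C\varepsilon^2(1+\iota)-C\varepsilon\iota^\gamma(1+\iota)^{1-\gamma}.\tag{3.4}$$
By (2.5), $N(\psi)\ge-C(1+\iota)$. Hence $c\iota\le C\varepsilon(1+\iota)$, and so $\iota\le C\varepsilon$ for small $\varepsilon$.

Now (3.4) gives $N(\psi)\le\mathcal D(\varphi)+C\varepsilon^\gamma$. From (3.3) and (E1) we get $p\le C\varepsilon^\gamma$ and $|E'_g(\psi)-E'_g(\varphi)|\le C\varepsilon^\gamma\|g\|_{C^0}$. Lemma 2.1 gives $|E'_g(\psi)-E_g(\psi)|\le C\varepsilon\|g\|_{C^1}$.

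Take $u_0=\psi+p$. The translation changes $N$ by at most $Cp$, and $E_g$ by at most $Cp\|g\|_{C^0}$. ∎

## 4. Reduction to a bounded family

Let $\Lambda\subset\mathbb Q$ be finite. Let $m$ be such that $mL$ is very ample, with no higher cohomology, on every fibre. We say that $\varphi$ has *type* $(m,\Lambda)$ if it is given by (2.1), where $(s_i)$ is an eigenbasis of $H^0(mL)$, all $\lambda_i$ lie in $\Lambda$, and $\max\lambda_i=0$.

**Lemma 4.1.** *For each rational $\delta\in(0,1)$ there is a pair $(m,\Lambda)$ with the following property. On any fibre, if $u\in\mathcal H(L)$ has $\sup u=0$ and $J(u)=1$, then some $\varphi$ of type $(m,\Lambda)$ satisfies*
$$\varphi\le u+\delta A,\qquad E(\varphi)\ge E(u)-\delta.$$

*Proof.* **Step 1: uniform data.** There is an integer $q\ge1$ such that every fibre has a log resolution $\pi:Y\to X$, with $K_Y+\Delta_Y=\pi^*K$, satisfying:

- (i) there are a very ample divisor $H$ and an effective divisor $G\ge\Delta_Y$ with $K_Y+(n+1)H+G\sim q\pi^*L$;
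- (ii) $\nu(s)\le qkA(\nu)$ for all $\nu$, all $k$ and all nonzero $s\in H^0(kL)$.

On a single fibre, (i) holds for all large $q$ because $\pi^*L$ is big. For (ii), the multiplicities of $\pi^*\operatorname{div}s$ are at most $k\pi^*L\cdot H^{n-1}$, so $\nu(s)\le k(\pi^*L\cdot H^{n-1})A_Y(\nu)$. Also $A\ge(1-\beta)A_Y$, where $\beta\in[0,1)$ is an upper bound for the coefficients of $\Delta_Y$.

These data spread out from the generic fibre to a dense open subset of $B$. Noetherian induction gives a uniform $q$.

**Step 2: truncation.** Put $\delta_1=\delta/(2V)$. Fix $R\in\delta_1\mathbb N$ with $R>q^n/(V\delta^n)$. We claim that
$$u+\delta A\ge-R.\tag{4.1}$$
The jumps of $\mathcal F_u$ are nonpositive, and $E(u)=-1$. So $\mathcal F_u^{-R}H^0(kL)$ has codimension at most $(R^{-1}+o(1))k^n/n!$. For large divisible $k$ this is less than $h^0(lL)$, where $l=k\delta/q$.

Given $\nu$, choose $s'\in H^0((k-l)L)$ with $\nu(s')=0$. By the dimension count, some nonzero $s\in H^0(lL)$ has $ss'\in\mathcal F_u^{-R}$. Then (ii) gives $-R\le\nu(s)/k+u(\nu)\le\delta A(\nu)+u(\nu)$, which proves the claim.

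**Step 3: construction.** Let $\Lambda=\delta_1\mathbb Z\cap[-R,0]$. Take $m$ large, with
$$m\ge(q^2+1)/\delta,\qquad m\ge2nqVR/\delta.$$
For $\lambda\in\Lambda$ put $W_\lambda=\mathcal F^\lambda_{u+\delta A}H^0(mL)$. These spaces form a $T$-invariant flag, and $W_{-R}=H^0(mL)$ by (4.1).

Choose an adapted eigenbasis. Give each vector the largest $\lambda\in\Lambda$ for which it lies in $W_\lambda$, and define $\varphi$ by (2.1). Then $-R\le\varphi\le u+\delta A$. Moreover $\varphi(\nu)\ge\lambda-\nu(s)/m$ for all $s\in W_\lambda$.

**Step 4: the energy.** Fix $\lambda\in\Lambda$, and let $h_\lambda(\nu)=\nu(\mathfrak a)/d$ be attached to $u$ as in §2.4. By (ii), $h_\lambda\le qA$. The multiplier ideal $\mathcal J=\mathcal J(Y,\mathfrak a^{(m-q)/d})$ satisfies
$$(m-q)h_\lambda(\nu)-A_Y(\nu)\le\nu(\mathcal J)\le(m-q)h_\lambda(\nu).$$
The left inequality follows from the definition. The right one follows from subadditivity, which gives $\mathfrak a^{m-q}\mathcal O_Y\subset\mathcal J^d$ [La, §9.5].

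By Nadel vanishing and Castelnuovo–Mumford regularity [La, §9.4], the sheaf
$$\mathcal O_Y\big(K_Y+(n+1)H+(m-q)\pi^*L\big)\otimes\mathcal J$$
is globally generated. Multiply its sections by the equation of $G$. We obtain sections $s\in H^0(X,mL)$ with
$$\nu(s)\ge\nu(\mathcal J)+\nu(G)\ge(m-q)h_\lambda(\nu)-A(\nu)\ge mh_\lambda(\nu)-(q^2+1)A(\nu).$$
By (2.6) they lie in $W_\lambda$. In particular $W_0\ne0$, so $\varphi$ has type $(m,\Lambda)$.

Since $K_Y+(n+1)H$ is globally generated, there is a nonzero $s_G\in H^0(qL)$ with $\pi^*\operatorname{div}s_G\ge G$. For each $\nu$, one of the sections above has $\nu(s)=\nu(\mathcal J)+\nu(G)$. Hence
$$\varphi(\nu)\ge\lambda-\frac{(m-q)h_\lambda(\nu)+\nu(s_G)}m.$$
By (2.6), multiplication by $s_G^k$ therefore embeds $\mathcal F_u^\lambda H^0(k(m-q)L)$ into $\mathcal F_\varphi^\lambda H^0(kmL)$.

For $\lambda<0$ write $\operatorname{vol}_u(\lambda)=\lim n!\,k^{-n}\dim\mathcal F_u^\lambda H^0(kL)$, and similarly for $\varphi$. We have shown that, for negative $\lambda\in\Lambda$,
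$$\operatorname{vol}_\varphi(\lambda)\ge(1-q/m)^n\operatorname{vol}_u(\lambda)\ge\operatorname{vol}_u(\lambda)-nqV/m.$$
Both functions are nonincreasing with values in $[0,V]$. Comparing Riemann sums gives
$$E(\varphi)=\int_{-R}^0(\operatorname{vol}_\varphi-V)\,d\lambda\ge\int_{-R}^0(\operatorname{vol}_u-V)\,d\lambda-V\delta_1-\frac{nqVR}m\ge E(u)-\delta.\qquad∎$$

**Proposition 4.2.** *For each small $\varepsilon$ there is a pair $(m,\Lambda)$ with the following property. On any fibre, if $u\in\mathcal H(L)$ satisfies (3.1), then some $\varphi$ of type $(m,\Lambda)$ satisfies*
$$\mathcal D(\varphi)\le N(u)+C\varepsilon,\qquad|E'_g(\varphi)-E_g(u)|\le C\varepsilon\|g\|_{C^1}.$$

*Proof.* Take $\varphi$ from Lemma 4.1, with $\delta^\gamma\le\varepsilon^2$. By (2.5) and (3.1), $\int A\,\mathrm{MA}(u)\le C$.

Put $\chi=\max(\varphi,u)$, so that $\chi\le u+\delta A$. By (2.2), $E(\chi)-E(u)\le C\delta$, and hence also $E(\chi)-E(\varphi)\le C\delta$. Since $\chi\ge u$ and $\chi\ge\varphi$, applying (2.2) with base point $\chi$ gives $I(\chi,u),I(\chi,\varphi)\le C\delta$. Thus $I(\varphi,u)\le C\delta$. Now (E1), Lemma 2.1 and (2.3) give
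$$|E'_g(\varphi)-E'_g(u)|\le C\varepsilon^2\|g\|_{C^0}.$$
Together with Lemma 2.1, this proves the second assertion. It also gives
$$E'_v(\varphi)\ge E_v(u)+\varepsilon\frac d{dt}\Big|_{t=0}E_{v,L+t\Theta}(u)-C\varepsilon^2.$$
On the other hand, $(1+a\varepsilon)P\varphi\le u+(\varepsilon+\delta)A$. So by (2.2),
$$(1+a\varepsilon)E_v(P\varphi)\le(1+a\varepsilon)E_v(u)+\varepsilon\int(A-au)\,\mathrm{MA}_v(u)+C\delta.$$
Subtract the two inequalities and divide by $\varepsilon$. ∎

## 5. Specialization

Fix $\varepsilon$, $m$ and $\Lambda$. The data $(b,(s_i),(\lambda_i))$ defining potentials of type $(m,\Lambda)$ form a scheme $\mathcal P$ of finite type over $B$. Write $\varphi_x$ for the potential attached to $x\in\mathcal P$. "Very general" means outside a countable union of proper closed subsets.

**Lemma 5.1.** *The scheme $\mathcal P$ is covered by the images of finitely many smooth varieties $S\to\mathcal P$ such that:*

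1. *$E'_g(\varphi_x)$ is independent of $x\in S$, for every $g$;*
2. *$E_v(P\varphi_y)\le E_v(P\varphi_x)$ for very general $y\in S$ and all $x\in S$.*

*Proof.* By Noetherian induction, it suffices to take a smooth subvariety $S\subset\mathcal P$ and to prove (1) and (2) on a finite étale cover of a dense open subset.

Take an equivariant log resolution $\mathcal Y\to\mathcal X_S\times\mathbb A^1$ as in §2.1, for the tautological sections. By generic smoothness, after shrinking $S$ it restricts to a model for each $\varphi_x$. After a finite étale base change, each $Z_j$ is smooth and projective over $S$ with connected fibres. The numbers $e_j$, $\varphi_x(\nu_j)$ and $A(\nu_j)$ are then independent of $x$.

The integrals over $Z_{j,x}$ that define $E'_g$ are also independent of $x$. For polynomial $g$ they are equivariant intersection numbers, and the general case follows by uniform approximation. This proves (1).

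Write $f=f_{\varphi_x}$. By Lemma 3.2(1), $\mathcal F_f^\lambda H^0(X_x,kL)$ consists of the sections whose pullback vanishes on the fibre over $x$ of the divisor
$$\sum_j\max\big\{0,\lceil ke_j(\lambda-f(\nu_j))\rceil\big\}Z_j.$$
This divisor is flat and projective over $S$, so the vanishing is a closed condition. Hence the dimension of each $T$-weight space of $\mathcal F_f^\lambda H^0(X_x,kL)$ is upper semicontinuous in $x$.

Only countably many such functions of $x$ occur, and a very general $y$ minimizes all of them. Since $v>0$, assertion (2) follows from (E3)(a) and Lemma 3.2(2). ∎

The next lemma gives an inequality in the opposite direction. It needs no equisingularity.

**Lemma 5.2.** *Consider the pullback $\mathcal X\to\mathcal C$ of the family to a smooth affine curve with a point $0$. Let $s_i\in H^0(\mathcal X,m'L')$ be eigensections without common zeros that restrict to a basis on each fibre. Let $\lambda_i\in\mathbb Q$, and let $\varphi_t\in\mathcal H(L'_t)$ be the resulting potentials. Then*
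$$E_v(P\varphi_0)\le E_v(P\varphi_t)\quad\text{for very general }t\in\mathcal C.$$

*Proof.* Shrink $\mathcal C$ so that $K_{\mathcal C}$ and the divisor $0$ are linearly trivial. By inversion of adjunction, $(\mathcal X,\Delta)$ is klt. Take $k$ so large that sections of $kL$ extend from $X_0$ to $\mathcal X$, and that $r:=\varepsilon k/(1+a\varepsilon)>1$. Then
$$kL\sim_{\mathbb Q}r(K+\varepsilon^{-1}L').$$

The functions $h_\lambda$ of §2.4 are defined by the $s_i$ both on $\mathcal X$ and on each fibre. Call a section $s$ of $kL$, on $\mathcal X$ or on a fibre, *$\lambda$-good* if
$$\nu(s)/r+A(\nu)\ge h_\lambda(\nu)/\varepsilon$$
for every divisorial valuation $\nu$ centred on that variety. Here $A$ is the log discrepancy of the corresponding pair.

The $\lambda$-good sections form a $T$-invariant vector space. On $X_t$ this space is $\mathcal F_{f_{\varphi_t}}^{\lambda/(1+a\varepsilon)}H^0(kL)$, by (2.6). Every section is $\lambda_*$-good, where $\lambda_*=\min\lambda_i$.

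*Claim. Let $\lambda_*<\lambda\le\max\lambda_i$ be rational, and let $s^0\ne0$ be $\lambda$-good on $X_0$. Then for every rational $\lambda'<\lambda$, the section $s^0$ has a $\lambda'$-good extension to $\mathcal X$.*

Suppose $s$ is a $\mu$-good extension of $s^0$. We construct a better one. Write $h_\lambda(\nu)=\nu(\mathfrak a)/d$, and fix a rational $\kappa\in(0,1)$. Let $\pi:Y\to\mathcal X$ be a log resolution of $\Delta+X_0+\operatorname{div}s$ and of $\mathfrak a$. Write $\mathfrak a\mathcal O_Y=\mathcal O_Y(-F)$, and let $Y_0$ be the strict transform of $X_0$. Define $\Gamma$ by
$$K_Y+Y_0+\Gamma=\pi^*(K_{\mathcal X}+\Delta+X_0)+\Big(1-\frac1r\Big)\pi^*\operatorname{div}s+\frac{1-\kappa}{\varepsilon d}F.$$
Then $Y_0$ is not a component of $\Gamma$, and $\pi_*\Gamma\ge0$. The divisor
$$k\pi^*L-(K_Y+Y_0+\Gamma)\sim_{\mathbb Q}\frac\kappa\varepsilon\pi^*L'+\frac{1-\kappa}\varepsilon\Big(\pi^*L'-\frac Fd\Big)$$
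is nef and big over $\mathcal C$. By Kawamata–Viehweg vanishing, $H^1(Y,k\pi^*L-\lfloor\Gamma\rfloor-Y_0)=0$.

Let $\nu$ be the valuation of a prime divisor on $Y_0$. By adjunction, the coefficient of $\Gamma|_{Y_0}$ along that divisor is
$$1-A(\nu)+\Big(1-\frac1r\Big)\nu(s^0)+\frac{1-\kappa}\varepsilon h_\lambda(\nu).$$
This is strictly less than $1+\nu(s^0)$, because $s^0$ is $\lambda$-good, $A(\nu)>0$ and $\kappa>0$. Since $Y_0+\Gamma$ has simple normal crossing support, it follows that $\operatorname{div}(\pi^*s^0)\ge\lfloor\Gamma\rfloor|_{Y_0}$.

By the vanishing, $\pi^*s^0$ extends to a section of $k\pi^*L-\lfloor\Gamma\rfloor$. Since $\pi_*\Gamma\ge0$, this section descends to an extension $s'\in H^0(\mathcal X,kL)$ of $s^0$, with $\pi^*\operatorname{div}s'\ge\lfloor\Gamma\rfloor$.

The pair $(Y,Y_0+\{\Gamma\})$ is log canonical. So for every divisorial $\nu$ centred on $\mathcal X$,
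$$\nu(s')+A(\nu)\ge\Big(1-\frac1r\Big)\nu(s)+\frac{1-\kappa}\varepsilon h_\lambda(\nu).$$
Insert $\nu(s)\ge r(h_\mu(\nu)/\varepsilon-A(\nu))$ and divide by $r$. By convexity of $h_\lambda$ in $\lambda$, and since $h_{\lambda_*}=0$,
$$\frac{\nu(s')}r+A(\nu)\ge\frac1\varepsilon\Big[\Big(1-\frac1r\Big)h_\mu(\nu)+\frac{1-\kappa}rh_\lambda(\nu)\Big]\ge\frac{h_{\mu'}(\nu)}\varepsilon,$$
where
$$\mu'=\Big(1-\frac1r\Big)\mu+\frac1r\big((1-\kappa)\lambda+\kappa\lambda_*\big).$$
So $s'$ is $\mu'$-good. Starting from $\mu=\lambda_*$, the iterates converge to $(1-\kappa)\lambda+\kappa\lambda_*$. Taking $\kappa$ small proves the claim.

If $s^0$ is an eigensection, we may project its extension to the same weight space. Goodness is a log canonicity condition, so it can be checked on one log resolution. By generic smoothness, a $\lambda'$-good section on $\mathcal X$ is therefore $\lambda'$-good on the general fibre. Extensions of linearly independent sections remain independent on the general fibre.

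Hence, for very general $t$ and all large $k$, the ordered jumps of $\mathcal F_{f_{\varphi_t}}$ in each weight space of $H^0(kL)$ are at least those of $\mathcal F_{f_{\varphi_0}}$. We conclude by (E3)(a) and Lemma 3.2(2). ∎

**Proposition 5.3.** *Every $b_0\in B$ has a Zariski open neighbourhood $U$ with the following property. If $b\in U$ and $\varphi\in\mathcal H(L_b)$ has type $(m,\Lambda)$, then there is $\varphi_0\in\mathcal H(L'_{b_0})$ with $\sup\varphi_0=0$ and*
$$\mathcal D(\varphi_0)\le\mathcal D(\varphi)+\varepsilon,\qquad|E'_g(\varphi_0)-E'_g(\varphi)|\le\varepsilon\|g\|_{C^0}.$$

*Proof.* For each of the finitely many varieties $S$ in Lemma 5.1, let $B_S$ be the closure of its image in $B$. Define
$$U=B\setminus\bigcup_{S:\ b_0\notin B_S}B_S.$$
If $b\in U$, then $\varphi=\varphi_x$ for a point $x$ of some $S$ with $b_0\in B_S$.

Compactify $S$ over $B$. Join a very general point of $S$ to a point over $b_0$ by an irreducible curve, and normalize. (If $S$ is a point, use a constant curve.) After shrinking, we obtain a smooth affine curve $\mathcal C\to B$ with $0\mapsto b_0$, and a lift $\mathcal C\setminus\{0\}\to S$. Let $\varphi_t$, $t\ne0$, be the corresponding potentials. By Lemma 5.1, for very general $t$,
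$$E'_g(\varphi_t)=E'_g(\varphi),\qquad E_v(P\varphi_t)\le E_v(P\varphi).\tag{5.1}$$

Regard $\varphi_t$ as an element of $\mathcal H(L'_t)$. It is given by eigensections $s_i$ of $m'L'$ over $\mathcal C\setminus\{0\}$ and by numbers $\lambda_i$ with maximum $0$. Take $m'$ so divisible that the modules $R_l=H^0(\mathcal X_{\mathcal C},lm'L')$ commute with base change and form an algebra generated by $R_1$. Adding sections with the number $\min\lambda_i$ does not change $\varphi_t$. So we may assume that the $s_i$ span $R_1\otimes\mathbb C(\mathcal C)$.

Define
$$\mathcal F^\lambda R_l=R_l\cap\operatorname{span}_{\mathbb C(\mathcal C)}\{s_{i_1}\cdots s_{i_l}:\ \lambda_{i_1}+\dots+\lambda_{i_l}\ge l\lambda\}.$$
These submodules are $T$-invariant and saturated, so they are subbundles. They restrict to a multiplicative filtration $\mathcal F_t$ on every fibre, including $t=0$. The characters and jumps of $\mathcal F_t$ do not depend on $t$. The jumps are rational and bounded, and their maximum is $0$.

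For very general $t$, every step of $\mathcal F_t$ is spanned by the monomials above. The potential of $\mathcal F_t$ is then $\varphi_t$ in every degree. By (E3)(b) and (5.1),
$$E'_g(\mathcal F_0)=E'_g(\mathcal F_t)=E'_g(\varphi).$$

Let $\varphi_0$ be the potential of $\mathcal F_0$ in degree $lm'$, so that $\sup\varphi_0=0$. By (E3)(b), as $l$ becomes more divisible, $E'_g(\varphi_0)\to E'_g(\varphi)$ uniformly for $|g|\le1$.

Near $0$, the module $R_l$ has an eigenbasis adapted to $\mathcal F$. Apply Lemma 5.2 to this basis. With (5.1) it gives $E_v(P\varphi_0)\le E_v(P\varphi)$. Both assertions now hold for sufficiently divisible $l$. ∎

**Proof of Theorem 3.1.** For small $\varepsilon$, take $(m,\Lambda)$ from Proposition 4.2 and then $U$ from Proposition 5.3. Let $b\in U$, and let $u$ satisfy (3.1). The two propositions give $\varphi_0\in\mathcal H(L'_{b_0})$ with $\sup\varphi_0=0$ and
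$$\mathcal D(\varphi_0)\le N(u)+C\varepsilon,\qquad|E'_g(\varphi_0)-E_g(u)|\le C\varepsilon\|g\|_{C^1}.$$
In particular $J'(\varphi_0)\le2$. By (2.4), $\mathcal D(\varphi_0)\le C_1$ with $C_1$ independent of $\varepsilon$. Proposition 3.3 then gives $u_0\in\mathcal H(L_{b_0})$ with $\sup u_0=0$ and
$$N(u_0)\le N(u)+C\varepsilon^\gamma,\qquad|E_g(u_0)-E_g(u)|\le C\varepsilon^\gamma\|g\|_{C^1}.$$
By (2.4), $M(u_0)\le M(u)+C\varepsilon^\gamma$. The constant $C$ does not depend on $\varepsilon$, so we may choose $\varepsilon$ with $C\varepsilon^\gamma\le\eta$. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** Take $T$ trivial and $M=VM^{\rm NA}$. By translation invariance and scaling, $\sigma(b)$ is the infimum of $M(u)$ over $u\in\mathcal H(L_b)$ with $\sup u=0$ and $J(u)=1$. It is finite by (2.5).

Apply Theorem 3.1 with $C_0=|\sigma(b_0)|+1$. For $b\in U$ and such a $u$, either $M(u)>C_0$ or
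$$M(u)\ge M(u_0)-\eta\ge\sigma(b_0)J(u_0)-\eta\ge\sigma(b_0)-C_0\eta.$$
So $\sigma\ge\sigma(b_0)-C_0\eta$ on $U$, and $\eta>0$ is arbitrary. ∎

For Theorem B we may assume that $B$ is normal, since normalization is finite and surjective.

A rational cocharacter $\xi$ of $T$ defines the *twist* $u_\xi$ of $u$. It shifts the jump of an eigensection of $kL$ with character $\alpha$ by $\langle\alpha,\xi\rangle/k$. Put $J_T(u)=\inf_\xi J(u_\xi)$.

Take $w=\ell^{\rm ext}w_0$, where $\ell^{\rm ext}$ is the affine function that makes the weighted Futaki invariant vanish. Then $M$ is invariant under twists and under adding constants. The weighted Futaki invariant and the Duistermaat–Heckman measure are given by equivariant characteristic numbers, so $\ell^{\rm ext}$ does not depend on $b$.

We use the following known result.

**YTD correspondence** ([AJL, Theorem 1], [JP, Theorem B], [Tr, Theorems A and C]). *Let $X$ be smooth, and let $T\subset\operatorname{Aut}(X,L)$ be a maximal torus. Then $c_1(L)$ contains a $(v,w_0)$-extremal metric if and only if $M\ge\sigma J_T$ on $\mathcal H(L)$ for some $\sigma>0$. In particular, if $\operatorname{Aut}(X,L)$ is finite, a cscK metric exists if and only if $(X,L)$ is uniformly K-stable.*

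**Proof of Theorem B.** (1) The Lie algebra of $\operatorname{Aut}(X_b,L_b)$ is the space of sections of the Atiyah bundle of $L_b$, modulo constants. So finiteness of this group is a Zariski open condition. Now apply Theorem A and the correspondence.

(2) Let $b_0$ lie in the set. The centralizer of $T$ in $\operatorname{Aut}(X_{b_0},L_{b_0})$ has identity component $T$ [AJL, §1.3]. By upper semicontinuity for the $T$-invariant sections of the Atiyah bundle, the same holds on a Zariski neighbourhood of $b_0$. So $T$ is maximal there. It remains to propagate the inequality $M\ge\sigma J_T$.

Let $(\ell_i)$ be a basis of the affine functions of Duistermaat–Heckman mean zero, and put $\mathbf p(u)=(E_{\ell_i}(u))_i$. This vector is unchanged by adding constants to $u$, and
$$|\mathbf p(u)|\le CJ(u),\qquad\mathbf p(u_\xi)=\mathbf p(u)+Q\xi,\qquad|J(u_\xi)-J(u)|\le C|\xi|.$$
Here $Q$ is a covariance matrix of the Duistermaat–Heckman measure. It is invertible because $T$ acts faithfully. Thus $|\xi|\le C(J(u_\xi)+|\mathbf p(u)|)$ for every $\xi$, and so
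$$J\le C_2(J_T+|\mathbf p|)$$
for some constant $C_2$. On $X_{b_0}$ we therefore have $M\ge\sigma(J/C_2-|\mathbf p|)$.

Apply Theorem 3.1 with $C_0=\sigma/C_2$ and $\eta$ small. Let $b\in U$ and $u\in\mathcal H(L_b)$. If $J_T(u)=0$, then $M(u)\ge0$ by (2.5) and twist invariance.

Otherwise we can twist, translate and rescale so that $\sup u=0$, $J(u)=1$ and $|\mathbf p(u)|\le\eta$. Then either $M(u)>C_0$ or
$$M(u)\ge M(u_0)-\eta\ge\sigma\Big(\frac{1-\eta}{C_2}-C\eta\Big)-\eta\ge\frac\sigma{2C_2}.$$
Since $J_T(u)\le1$, we get $M\ge\frac{\sigma}{2C_2}J_T$ on $\mathcal H(L_b)$ in all cases.

(3) By Noetherian induction, it suffices to show that each closed subvariety $B_1\subset B$ has a dense open subset that is contained in the locus or disjoint from it.

Spread out a maximal torus of the automorphism group of the geometric generic fibre over $B_1$. This gives a dominant generically finite map $B_2\to B_1$, with $B_2$ smooth, and a torus acting on the pulled-back polarized family. After shrinking $B_2$, the torus is maximal in every fibre [SGA3, Exp. XII, §1].

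By Calabi's theorem, an extremal metric is invariant under a maximal compact torus, and such tori are conjugate. So (2), with $v=w_0=1$, shows that the extremal locus in $B_2$ is open. The cscK locus in $B_2$ equals it if $\ell^{\rm ext}$ is constant, and is empty otherwise. In either case the locus is empty or dense open in $B_2$. Chevalley's theorem finishes the proof. ∎

## 7. Proof of Theorem C

We combine Theorem B(1) with Donaldson's theorem on asymptotic Chow stability. The degree from which a given manifold is Chow stable depends on the manifold. The next lemma removes the need for a uniform degree. It is a variant of Kleiman's argument for Chevalley's projectivity criterion [Kl].

Let $\mathsf M$ be an algebraic space of finite type over $\mathbb C$. For $\lambda\in\operatorname{Pic}(\mathsf M)_{\mathbb Q}$, consider the affine open sets of the form $\{s\ne0\}$, with $s$ a section of a positive multiple of $\lambda$. Let $Z(\lambda)$ be the complement of their union. If $Z(\lambda)=\emptyset$, then $\mathsf M$ is a scheme and $\lambda$ is ample, so $\mathsf M$ is quasi-projective.

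**Lemma 7.1.** *Let $W\subset\operatorname{Pic}(\mathsf M)_{\mathbb Q}$ be a finite-dimensional subspace. Suppose every finite set of points is disjoint from $Z(\lambda)$ for some $\lambda\in W$. Then $Z(\lambda)=\emptyset$ for some $\lambda\in W$.*

*Proof.* Multiplying sections shows that $Z(\lambda)\subset\bigcup Z(\lambda_i)$ whenever $\lambda$ is a rational convex combination of the $\lambda_i$.

We show by induction on $d$ that each closed set $Y$ of dimension at most $d$ is disjoint from some $Z(\lambda)$ with $\lambda\in W$. The case $d=0$ is the hypothesis.

Let $d>0$ and $r=\dim W$. Fix a point on each irreducible component of $Y$. Choose $\lambda_1,\dots,\lambda_{r+2}\in W$ successively, so that $Z(\lambda_i)$ avoids these points and the sets $Y\cap Z(\lambda_j)$ for $j<i$. This is possible by induction, because the set to be avoided has dimension less than $d$. The sets $Y\cap Z(\lambda_i)$ are then pairwise disjoint.

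By Radon's theorem, some $\lambda$ is a rational convex combination of each of two disjoint subfamilies of the $\lambda_i$. Then $Y\cap Z(\lambda)$ is contained in two disjoint sets, so it is empty. ∎

**Proof of Theorem C.** Let $h$ be the Hilbert polynomial. Consider the stack of smooth connected polarized varieties $(X,L)$ with Hilbert polynomial $h$, rigidified by the scalar automorphisms of $L$. It is algebraic, and it is of finite type by Matsusaka's big theorem. By Theorem B(1), the cscK manifolds with finite automorphism group form an open substack $\mathcal U$. It is Deligne–Mumford because its stabilizers are finite.

*Chow forms.* For all large $k$ we have $\mathcal U=[H_k/\mathrm{PGL}_{h(k)}]$, where $H_k$ parametrizes objects of $\mathcal U$ with a projective frame of $H^0(kL)$. The map from $H_k$ to the Hilbert scheme is separated and quasi-finite. Indeed, the relative Picard scheme is separated, and a line bundle has only finitely many $k$-th roots.

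A smooth subvariety is determined by its Chow form. So the Chow form defines a separated, quasi-finite, $\mathrm{SL}_{h(k)}$-equivariant morphism $c_k$ from $H_k$ to a projective space [GIT, §5.4]. By Zariski's main theorem, $c_k$ is quasi-affine.

Let $\mathcal U_k\subset\mathcal U$ be the open substack of points that are properly stable, in Mumford's sense, for $c_k^*\mathcal O(1)$. Proper stability pulls back under quasi-affine equivariant maps [GIT, Proposition 1.18]. So $\mathcal U_k$ contains every $(X,L)\in\mathcal U$ for which $(X,kL)$ is Chow stable.

By Donaldson [D1, Corollary 4], a cscK manifold with finite $\operatorname{Aut}(X,L)$ is Chow stable for all sufficiently large $k$. Therefore:

$$\text{every finite set of points of }\mathcal U\text{ lies in }\mathcal U_k\text{ for all large }k.\tag{7.1}$$

*Separatedness.* The action on the properly stable locus is proper [GIT, Corollary 2.5], so each $\mathcal U_k$ is separated. By (7.1), the open sets $\mathcal U_k\times\mathcal U_k$ cover $\mathcal U\times\mathcal U$. Hence the diagonal of $\mathcal U$ is proper. By the Keel–Mori theorem, $\mathcal U$ has a separated coarse moduli space $\mathsf M$ of finite type. Moreover $\operatorname{Pic}(\mathsf M)_{\mathbb Q}=\operatorname{Pic}(\mathcal U)_{\mathbb Q}$.

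*Quasi-projectivity.* The bundle $c_k^*\mathcal O(1)$ descends to a class $\lambda_k\in\operatorname{Pic}(\mathsf M)_{\mathbb Q}$. By definition, a properly stable point of $H_k$ lies in an affine set $\{s\ne0\}$, where $s$ is an invariant section of a power of $c_k^*\mathcal O(1)$. The image of this set in $\mathsf M$ is the spectrum of its ring of invariants, so it is affine. Thus $Z(\lambda_k)$ is disjoint from the image of $\mathcal U_k$.

It remains to see that the $\lambda_k$ span a finite-dimensional space. We may check this on the $\mathbb G_m$-gerbe over $\mathcal U$ that carries the universal family $\pi$ with its line bundle $L$, since pullback to the gerbe is injective on Picard groups.

By Knudsen–Mumford [KM, Theorem 4], the class $\det R\pi_*(jL)$ is a polynomial in $j$ of degree at most $n+1$. The Chow line bundle is the leading coefficient of the corresponding polynomial for $\mathcal O(1)$. In our normalization,
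$$\mathcal O(1)=kL-h(k)^{-1}\pi^*\det\pi_*(kL).$$
So every $\lambda_k$ is a rational combination of the classes $\det R\pi_*(jL)$, and these span a space of dimension at most $n+2$.

By (7.1) and Lemma 7.1, $\mathsf M$ is a quasi-projective scheme. ∎
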